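\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\def \F {\mathcal F}
\def \LL {\mathcal L}
\def \C{\mathbb{C}}
\def \N{\mathbb{N}}
\def \R{\mathbb{R}}
\def \Z{\mathbb{Z}}
\def \T{\mathbb{T}}
\def \one{\mathbf{1}}
\def \eps{\varepsilon}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{prop}[theorem]{\bf Proposition}
\newtheorem{cor}[theorem]{\bf Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\title[Monotone potentials in an arbitrary background]{Localization for monotone quasiperiodic potentials in an arbitrary background}
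\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every discrete Schr\"odinger operator on $\Z$ becomes Anderson localized after adding an arbitrarily weak Lipschitz monotone quasiperiodic potential with almost any frequency. More generally, we obtain spectral and dynamical localization for almost every $\alpha$ for the potential $f_n(n^p\alpha)$, where $\{f_n\}$ is any sequence of periodic, uniformly piecewise Lipschitz monotone functions. No stationarity, continuity or integrability is assumed.
\end{abstract}
\maketitle

\section{Introduction and main results}
This paper concerns operators on $\ell^2(\Z)$ of the form
\beq
\label{h_def}
(H(\alpha)\psi)(n)=\psi(n+1)+\psi(n-1)+f_n(n^p\alpha)\psi(n),\quad \alpha\in\T=\R/\Z,
\eeq
where $p\in\N$ is fixed. The main case is $p=1$. The functions $f_n$ need not be related to each other. We only ask that they belong to one class $\F(\gamma,J)$, with $0<\gamma\le 1$ and $J\in\N$. This class consists of the functions $f$ with the following properties.
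\begin{enumerate}
\item[$(\F_1)$] $f\colon\R\to\R$ is $1$-periodic.
\item[$(\F_2)$] There are {\it break points} $\beta^1,\ldots,\beta^J\in\T$, not necessarily distinct, such that $f(y)-f(x)\ge\gamma(y-x)$ whenever $x<y$ and $[x,y]$ contains no break point modulo $1$.
\end{enumerate}
The values at the break points are arbitrary. We denote the break points of $f_n$ by $\beta_n^i$. The basic examples are the sawtooth $\lambda\{x\}$ and the Maryland potential $\lambda\tan(\pi x)$, $\lambda>0$. The class is invariant under translations and under adding constants, so that $f_n$ may contain an arbitrary phase and an arbitrary background potential.

For $p=1$ and $f_n=f(x+\cdot)$, the study of these operators began with the exactly solvable Maryland model \cite{GFP} and its perturbative extensions \cite{BLS}. Localization at all couplings, for Diophantine $\alpha$ and almost every $x$, was derived from monotonicity by Jitomirskaya and Kachkovskiy \cite{JK1} for bounded $f$, and by Kachkovskiy \cite{K} for unbounded $f$. Their method has since reached the sharp arithmetic transition \cite{JK2}, potentials with flat pieces \cite{JLS}, and weak long-range hopping \cite{Cao}. It uses the rotation in an essential way: the number of box eigenvalues below a given energy is almost independent of the phase, and this rules out resonances. A background potential destroys this property.

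As pointed out in \cite[Remark 1.6]{K}, these results resemble those for the one-dimensional Anderson model. In the random case, however, much more is true. An arbitrarily weak independent random potential causes localization on top of any bounded background \cite{KS,DKS,GK}. One may therefore ask whether monotone potentials localize because of their rigid structure, or whether monotonicity alone can do the work of independence. We show that it can, and that the frequency is the only random parameter needed.

\begin{theorem}
\label{main}
Let $p\in\N$, and let $\{f_n\}_{n\in\Z}$ be any sequence in $\F(\gamma,J)$. Then, for a.~e. $\alpha$, the operator $H(\alpha)$ has pure point spectrum, and each eigenfunction is $O(e^{-|n|^b})$ for every $b<1$. Moreover, for all $m\in\Z$ and $A>0$ there is $C$ such that
\beq
\label{dynloc}
\sup_{t\in\R}\left|\langle e^{-itH(\alpha)}\one_{[-A,A]}(H(\alpha))e_m,e_n\rangle\right|\le Ce^{-|n|^{1/5}},\quad n\in\Z.
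\eeq
\end{theorem}

In this generality the decay need not be exponential, see Proposition \ref{example}. It becomes exponential under a mild assumption. We say that the break points are {\it regularly distributed} if, for all $k\ne0$ and all $i,j$, the empirical distribution of the points $\beta^i_{n+k}-\beta^j_n\in\T$, $-N<n\le N$, has a weak limit as $N\to\infty$. The limit is allowed to be any measure, including a point mass.

\begin{theorem}
\label{main_exp}
In the setting of Theorem $\ref{main}$, suppose that either $p\ge2$, or $p=1$ and the break points are regularly distributed. Then, for a.~e. $\alpha$, there is $c>0$ such that each eigenfunction of $H(\alpha)$ is $O(e^{-c|n|})$. If $p\ge2$, then $c$ depends only on $\gamma$ and $J$.
\end{theorem}

Let $(\Delta\psi)(n)=\psi(n+1)+\psi(n-1)$. Taking $f_n=\lambda f(x+\cdot)+W(n)$, we obtain the statement from the title.

\begin{cor}
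\label{background}
Let $W\colon\Z\to\R$ be any sequence, and let $f\in\F(\gamma,J)$, $\lambda>0$, $x\in\R$. Then, for a.~e. $\alpha$, the operator
$$
\Delta+W(n)+\lambda f(x+n\alpha)
$$
has pure point spectrum with exponentially decaying eigenfunctions.
\end{cor}

The growth estimate behind these results has a version valid for every irrational frequency and every energy.

\begin{theorem}
\label{main_pos}
Let $\alpha$ be irrational, and let all $f_n\in\F(\gamma,1)$ have the break point $0$. Denote by $H_I(x)$ the restriction of $\Delta+f_n(x+n\alpha)$ to a finite interval $I\subset\Z$. There are $c,C>0$, depending only on $\alpha$ and $\gamma$, such that
$$
\int_0^1\log|\det(H_I(x)-E)|\,dx\ge c|I|-C\quad\text{for all }I\text{ and all }E\in\R.
$$
\end{theorem}

\begin{remark}
Theorem \ref{main_exp} covers the potentials $F(x+n\alpha,T^n\omega)$, where $T$ is any invertible map preserving a probability measure and $F(\cdot,\omega)\in\F(\gamma,J)$. If the break points depend measurably on $\omega$, they are regularly distributed for a.~e. $\omega$ by Birkhoff's theorem. If they do not depend on $\omega$, the same holds for all $\omega$. This includes multi-frequency quasiperiodic potentials that are Lipschitz monotone in one variable and have no regularity in the others.
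\end{remark}

\begin{remark}
The exceptional set of frequencies has to depend on $\{f_n\}$, since for any given $\alpha$ one can take $W(n)=-\lambda f(x+n\alpha)$. Thus Corollary \ref{background} cannot hold under an arithmetic condition on $\alpha$ alone, and it does not replace the arithmetic results of \cite{JK1,K,JK2,JLS} for $W=0$. The subcritical almost Mathieu operator shows that monotonicity cannot simply be omitted.
\end{remark}

\begin{remark}
The case $p=2$ goes back to the work of Fishman, Grempel and Prange \cite{FGP} on the kicked rotor. Localization at all couplings was recently obtained by Shi and Wen \cite{SW} for the potential $\tan\pi(\theta+n^2\alpha)$, and in \cite{QS} for a class of quadratic skew-shift operators. These results concern a single sampling function, and overlap with the stationary case of Theorem \ref{main_exp} for $p=2$.
\end{remark}

\begin{remark}
The determinant in Theorem \ref{main_pos} is, up to sign, an entry of the transfer matrix. Hence, for $f_n=f$ or in any ergodic background, the Lyapunov exponent is at least $c$ at all energies. The question of uniform positivity was raised in \cite[Section 1]{K}, where positivity at almost every energy is deduced from \cite{SS}.
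\end{remark}

{\noindent\bf Structure of the paper. }In Section 2 we prove a deterministic finite-volume form of the main inequality of Kotani theory \cite{Kot,Sim}. Its defect controls the deviation of $\arg G(n,n)$ from the reflectionless value $\pi/2$. Section 3 contains the Wegner estimate, which is the finite-volume counterpart of \cite[Theorem 4.1]{K}.

The central step is in Section 4. When the phase goes around the circle, the drift of the eigenvalues has to be undone at the break points. We show that an isolated break point can only do so by creating reflection. This may be viewed as a quantitative form of the argument of Damanik and Killip \cite{DK}. The device of deleting the site at which the potential jumps is also used in \cite{K,JS,Cao}. As a result, each scale on which most break points are isolated adds a fixed amount to the ratio between the growth rate of the determinants at $E+i\eps$ and $\eps$. By the Wegner estimate, returning to the real axis reduces this ratio only by a bounded amount. Thus finitely many good scales give growth at every real energy. Section 5 shows that almost every $\alpha$ has enough good scales.

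In Section 6 we replace the phase average by the value at a fixed phase. Section 7 eliminates double resonances by varying the frequency, following the strategy of Bourgain and Goldstein \cite{BG}, with monotonicity in place of semi-algebraic sets. Section 8 contains the proof of Theorem \ref{main_pos} and the example without exponential decay.

\section{Preliminaries from spectral theory}
In this section $H=\Delta+V$, where $V=\{V_n\}$ is any real sequence. The operator is self-adjoint on the domain of $V$. By Schnol's theorem \cite{Ber}, its spectral measures are supported on the set of $E$ for which $H\psi=E\psi$ has a non-zero polynomially bounded solution.

For a finite set $\Lambda\subset\Z$, let $H_\Lambda$ be the restriction of $H$ to $\Lambda$, and let $E_j$ be its eigenvalues. We write $z=E+i\eps$, where $0<\eps\le1$ unless stated otherwise, and
$$
P_\Lambda(z)=\det(H_\Lambda-z),\quad G_\Lambda=(H_\Lambda-z)^{-1},\quad u_\Lambda(E,\eps)=\log|P_\Lambda(z)|,
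$$
$$
\Theta_\Lambda(E,\eps)=\sum_j\arg\frac1{E_j-z},\qquad T_\Lambda(E,\eps)=\im\tr G_\Lambda=\partial_\eps u_\Lambda=\partial_E\Theta_\Lambda.
$$
Arguments of points of the upper half-plane $\C_+$ are taken in $(0,\pi)$. Each term of $\Theta_\Lambda$ decreases with $E_j$. Since $G_\Lambda(n,n)=P_{\Lambda\setminus\{n\}}/P_\Lambda$ and the zeros of these two polynomials interlace,
\beq
\label{xi}
\Theta_\Lambda-\Theta_{\Lambda\setminus\{n\}}=\arg G_\Lambda(n,n).
\eeq
Up to a factor $\pi$, this is the xi function of \cite{GS}, taken at a complex energy.

For an interval $I=[n_1,n_2]\subset\Z$, Cramer's rule gives $|G_I(n_1,n_2)|=|P_I|^{-1}$. If $I$ is cut into $I_1=[n_1,n]$ and $I_2=[n+1,n_2]$, it also gives $P_{I_1}P_{I_2}/P_I=1-G_I(n,n+1)$. As $\|G_I\|\le1/\eps$, it follows that
\beq
\label{cut}
u_I\ge\log\eps,\qquad u_I\ge u_{I_1}+u_{I_2}-\log(2/\eps).
\eeq
Suppose that $H\psi=E\psi$, $n_1<n<n_2$, and $E$ is not an eigenvalue of $H_I$, $H_{[n_1,n-1]}$ or $H_{[n+1,n_2]}$. The Poisson formula and Cramer's rule imply
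\beq
\label{poisson}
|\psi(n)|\le\frac1{\dist(E,\sigma(H_I))}\left(\frac{|\psi(n_1-1)|}{|P_{[n_1,n-1]}(E)|}+\frac{|\psi(n_2+1)|}{|P_{[n+1,n_2]}(E)|}\right).
\eeq

In the next two proofs we take $I=[1,q]$ and use the numbers $a_n,b_n$ defined by $a_1=b_q=0$ and
\beq
\label{riccati}
a_{n+1}=\frac1{V_n-z-a_n},\qquad b_{n-1}=\frac1{V_n-z-b_n}.
\eeq
Apart from $a_1$ and $b_q$, they lie in $\C_+$. They satisfy
\beq
\label{riccati2}
\frac1{G_I(n,n)}=V_n-z-a_n-b_n,\qquad\frac1{P_I}=\prod_{n=1}^qa_{n+1}=\prod_{n=1}^qb_{n-1}.
\eeq
If $w\in\C_+$ and $w'=(V_n-z-w)^{-1}$, then $\im w\im w'\le1$, and hence
\beq
\label{twosteps}
\left(1+\frac\eps{\im w}\right)\left(1+\frac\eps{\im w'}\right)\ge(1+\eps)^2\ge e^{\eps}.
\eeq
We equip $\C_+$ with the hyperbolic metric $|dw|/\im w$. Holomorphic self-maps of $\C_+$ and the function $\arg w$ are $1$-Lipschitz in this metric.

\begin{lemma}
\label{removal}
Let $I$ be an interval, $n\in I$, $\ell\in\N$, and $S\subset I\cap(-\infty,n-\ell)$. Then
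$$
|\arg G_{I\setminus S}(n,n)-\arg G_I(n,n)|\le8e^{-\eps(\ell-1)/2}.
$$
\end{lemma}
\begin{proof}
Put $\theta=e^{-\eps(\ell-1)/2}$. We may assume that $S\ne\varnothing$ and $\theta<1/2$, so that $\ell\ge2$. Let $m=\max S$, and let $\Phi$ be the composition of the maps $w\mapsto(V_k-z-w)^{-1}$ for $k=m+1,\ldots,n-1$. Removing $S$ replaces $a_n=\Phi(a_{m+1})$ in \eqref{riccati2} by $\Phi(0)$.

There are at least $\ell\ge2$ maps in the composition, so the closure of $\Phi(\C_+)$ is a compact disc in $\C_+$. Let $\varrho$ be its hyperbolic radius. The hyperbolic derivative of $\Phi$ at the preimage of the hyperbolic center equals $\tanh(\varrho/2)$. On the other hand, each of the maps has hyperbolic derivative $(1+\eps/\im w)^{-1}$ at $w$. By \eqref{twosteps}, $\tanh(\varrho/2)\le\theta$. Hence the distance between $\Phi(0)$ and $\Phi(a_{m+1})$ is at most $2\varrho\le8\theta$. Finally, $a_n\mapsto G_I(n,n)$ is a holomorphic self-map of $\C_+$.
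\end{proof}

Define the {\it defect} of an interval $I$, and the angles $\varphi_n$, by
\beq
\label{defect}
D_I(E,\eps)=4(u_I-\eps T_I)+4\log(1/\eps)+8,\qquad\varphi_n=\arg G_I(n,n)-\frac\pi2.
\eeq

\begin{lemma}
\label{kotani}
We have $D_I\ge0$ and $4\eps T_I\ge\eps(|I|-3)-D_I$. Suppose that $\ell\in\N$, $\ell\eps\ge3$, and that the points of $S\subset I$ are at distance greater than $\ell$ from each other and from the endpoints of $I$. Then
$$
\sum_{n\in S}|\varphi_n|^3\le6D_I.
$$
\end{lemma}
\begin{proof}
Since $\im a_{n+1}=|a_{n+1}|^2(\eps+\im a_n)$, formula \eqref{riccati2} gives
$$
2u_I=\log\frac\eps{\im a_{q+1}}+\sum_{n=2}^q\log\left(1+\frac\eps{\im a_n}\right).
$$
Here $\im a_{q+1}\le1/\eps$. Adding the same identity for $b_n$, we obtain
\beq
\label{length}
4u_I+4\log\frac1\eps\ge\sum_{n=2}^{q-1}s_n,\qquad s_n=\log\left(1+\frac\eps{\im a_n}\right)+\log\left(1+\frac\eps{\im b_n}\right).
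\eeq
By \eqref{twosteps}, $s_n+s_{n+1}\ge2\eps$. This proves the bound on $T_I$.

For $1<n<q$ and $0\le\tau\le1$, consider two points of $\C_+$:
$$
\zeta_n^+(\tau)=b_n+i\eps(1-\tau),\qquad\zeta_n^-(\tau)=V_n-E-\overline{a_n}+i\eps\tau.
$$
Let $d$ be the hyperbolic distance between them, and put
$$
r=\tanh\frac d2=\frac{|\zeta_n^+-\zeta_n^-|}{|\zeta_n^+-\overline{\zeta_n^-}|},\qquad ds=\left(\frac\eps{\im\zeta_n^+}+\frac\eps{\im\zeta_n^-}\right)d\tau.
$$
In the variable $s$, the site $n$ becomes a segment of length $s_n$. We place these segments one after another. By \eqref{riccati}, the isometry $w\mapsto(V_{n+1}-E-w)^{-1}$ sends $\zeta^\pm_{n+1}(0)$ to $\zeta_n^\pm(1)$. Hence $r$ is a continuous function of $s$. Since $ds/d\tau$ is the sum of the hyperbolic speeds of the two points, $r$ is $\frac12$-Lipschitz.

Write $G=G_I(n,n)$. For all $\tau$ we have $\overline{\zeta_n^-}-\zeta_n^+=1/G$. Therefore, on the $n$-th segment,
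$$
1-r^2=4|G|^2\im\zeta_n^+\im\zeta_n^-,\qquad\im G=|G|^2(\im\zeta_n^++\im\zeta_n^-),
$$
and
\beq
\label{r_lower}
r\ge|G|\,|\re(1/G)|=|\sin\varphi_n|.
\eeq
The first two identities show that the integral of $(1-r^2)\,ds$ over this segment is $4\eps\im G$. The two endpoints of $I$ together contribute at most $8$ to $4\eps T_I$. Thus \eqref{length} implies
$$
D_I\ge\int r^2\,ds\ge0.
$$
For $n\in S$, the segments of the sites $n+1,\ldots,n+\ell$ have total length at least $\eps(\ell-1)\ge2$, and these groups of segments do not overlap. By \eqref{r_lower} and the Lipschitz bound, the integral of $r^2$ over such a group is at least $\frac23|\sin\varphi_n|^3\ge\frac16|\varphi_n|^3$.
\end{proof}

\section{Box eigenvalues and the averaged counting function}
We embed \eqref{h_def} into the family $H(x,\alpha)$ with the potential
$$
V_n=f_n(x+n^p\alpha),\quad x\in\R,
$$
so that $H(\alpha)=H(0,\alpha)$. In this section and the next one, $\alpha$ is fixed and arbitrary. Let $\nu_\Lambda(x,E)$ be the number of eigenvalues of $H_\Lambda(x,\alpha)$ in $(-\infty,E]$. For $x<y$, put
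$$
S_\Lambda(x,y)=\{n\in\Lambda\colon[x,y]+n^p\alpha\text{ contains a break point of }f_n\}.
$$
A given site belongs to $S_\Lambda(x,x+h)$ for a set of $x\in\T$ of measure at most $Jh$.

\begin{lemma}
\label{counting}
Let $\Lambda\subset\Z$ be finite.
\begin{enumerate}
\item The function $E\mapsto\int_0^1\nu_\Lambda(x,E)\,dx$ is Lipschitz with constant $J|\Lambda|/\gamma$.
\item The variation of $\nu_\Lambda(\cdot,E)$ over a period is at most $4J|\Lambda|$.
\item For all $E$ and $\tau>0$ there is a $1$-periodic function $\omega\ge0$, $\int_0^1\omega\,dx\le4J|\Lambda|\tau$, with the following property. If each phase $x+n^p\alpha$, $n\in\Lambda$, is changed by at most $\tau$, then $\nu_\Lambda(x,E)$ changes by at most $\omega(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Outside of $S_\Lambda(x,y)$, the potential at the phase $y$ exceeds that at the phase $x$ by at least $\gamma(y-x)$. By the min-max principle,
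\beq
\label{minmax}
\nu_\Lambda(y,E)\le\nu_\Lambda(y,E+\gamma(y-x))\le\nu_\Lambda(x,E)+\#S_\Lambda(x,y).
\eeq
Setting $y=x+h$ and integrating over $x$, we get (1). In a partition of the circle into closed arcs, each point belongs to at most two arcs. Hence, by \eqref{minmax}, the positive increments of $\nu_\Lambda(\cdot,E)$ add up to at most $2J|\Lambda|$. Periodicity now gives (2).

In (3), the same comparison shows that the original and the modified counting functions both lie between $\nu_\Lambda(x+\tau,E)-\#S$ and $\nu_\Lambda(x-\tau,E)+\#S$, where $S=S_\Lambda(x-\tau,x+\tau)$. Let $\omega(x)$ be the difference of these two bounds. Then $\int_0^1\omega\,dx=2\int_0^1\#S\,dx\le4J|\Lambda|\tau$.
\end{proof}

\section{Lower bounds on determinants at complex energies}
For the rest of the paper, we fix
$$
\kappa=\frac\gamma{1000J},\qquad R=4\log\frac1\kappa,
$$
and write $\|x\|=\dist(x,\Z)$. A {\it scale} is a power of two $\ell\ge2R$. Given $0<\delta\le\kappa$, we call a site $n$ {\it crowded} on the scale $\ell$ if
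\beq
\label{crowded}
\left\|\beta_{n+k}^i-\beta_n^j-\bigl((n+k)^p-n^p\bigr)\alpha\right\|\le\frac\delta\ell\quad\text{for some }0<|k|\le\ell\text{ and }1\le i,j\le J.
\eeq
Let $Q_\ell(I)$ be the number of such sites in $I$. Since no integrability of $f_n$ is assumed, we work with the truncated defect
$$
D_I^*=\min\{D_I,\eps|I|\}.
$$

\begin{prop}
\label{gain}
Let $\ell$ be a scale, $0<\delta\le\kappa$, and $R/\ell\le\eps\le2R/\ell$. For every interval $I$ and every $E\in\R$,
$$
\int_0^1D_I^*(x;E,\eps)\,dx\ge\frac{\kappa^2\delta}\ell\bigl(\kappa|I|-Q_\ell(I)-3\ell\bigr).
$$
\end{prop}
\begin{proof}
Denote the left hand side by $\overline D$ and put $h=\delta/\ell$, so that $h\le\kappa\eps$. We may assume that $Q_\ell(I)+3\ell<\kappa|I|$, and we will show that $\overline D\ge\kappa^3h|I|$. We may also assume that $\overline D\le\eps|I|/4$. Since $T_I\ge0$, Lemma \ref{kotani} gives $4\eps T_I\ge\eps(|I|-3)-D_I^*$. As $|I|\ge12$, we obtain
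\beq
\label{T_lower}
\int_0^1T_I(x;E)\,dx\ge|I|/8.
\eeq
Here and below, $\eps$ is omitted from the notation.

Fix $x$ and let $S=S_I(x,x+h)$. After the sites of $S$ are deleted, the family is monotone: $H_{I\setminus S}(x+h,\alpha)\ge H_{I\setminus S}(x,\alpha)+\gamma h$. Hence
\beq
\label{monotone}
\Theta_{I\setminus S}(x+h;E)\le\Theta_{I\setminus S}(x;E-\gamma h).
\eeq
Let us delete these sites one by one, from left to right. By \eqref{xi}, at any phase and energy,
$$
\Theta_I-\Theta_{I\setminus S}=\sum_{n\in S}\left(\frac\pi2+\widetilde\varphi_n\right),\qquad\widetilde\varphi_n=\arg G_{I\setminus\{m\in S\colon m<n\}}(n,n)-\frac\pi2.
$$
A diagonal Green's function is a holomorphic self-map of $\C_+$ as a function of $z$. Thus, replacing $E-\gamma h$ by $E$ changes $\widetilde\varphi_n$ by at most $\gamma h/\eps\le\kappa$. The terms $\pi/2$ cancel in \eqref{monotone}, and we arrive at
\beq
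\label{sumrule}
\Theta_I(x+h;E)-\Theta_I(x;E-\gamma h)\le\sum_{n\in S}\bigl(|\widetilde\varphi_n(x+h;E)|+|\widetilde\varphi_n(x;E)|+\kappa\bigr).
\eeq
We integrate this inequality over $x$. By periodicity, the left hand side becomes
$$
\int_0^1\int_{E-\gamma h}^ET_I(x;E')\,dE'\,dx\ge\frac{\gamma h|I|}{16},
$$
where we used \eqref{T_lower} and the bound $|\partial_E\log T_I|\le1/\eps$.

To estimate the right hand side, call a site of $I$ bad if it is crowded or lies within distance $\ell$ from an endpoint of $I$, and good otherwise. There are at most $\kappa|I|$ bad sites, and for them we use $|\widetilde\varphi_n|\le\pi/2$. A good site of $S$ is at distance greater than $\ell$ from all other sites of $S$, by \eqref{crowded}. For such a site, Lemma \ref{removal} gives
$$
|\widetilde\varphi_n|\le|\varphi_n|+8e^{-R/4}\le9\kappa+\kappa^{-2}|\varphi_n|^3.
$$
At each of the phases $x$ and $x+h$, the sum of $|\varphi_n|^3$ over the good sites of $S$ is at most $6D_I$ by Lemma \ref{kotani}. It is also at most $(\pi/2)^3|I|/\ell\le\eps|I|$, and hence at most $6D_I^*$. Recall that each site belongs to $S$ for a set of $x$ of measure at most $Jh$. Altogether,
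$$
\frac{\gamma h|I|}{16}\le(1+\pi+18)\kappa Jh|I|+12\kappa^{-2}\overline D\le\frac{\gamma h|I|}{32}+12\kappa^{-2}\overline D.
$$
Therefore $\overline D\ge\kappa^2\gamma h|I|/384\ge\kappa^3h|I|$.
\end{proof}

The contributions of different scales add up.

\begin{theorem}
\label{growth}
Let $\LL$ be a finite non-empty set of scales, $\eps=1/\max\LL$, and $0<\delta\le\kappa$. For every interval $I$ and every $E\in\R$,
$$
\int_0^1\min\{u_I(x;E,\eps),|I|\}\,dx\ge\frac{\kappa^2\delta\eps}{8R}\sum_{\ell\in\LL}\bigl(\kappa|I|-Q_\ell(I)-3\ell\bigr)-\log\frac1\eps-2.
$$
\end{theorem}
\begin{proof}
The definition \eqref{defect} can be rewritten as
$$
-\partial_y\frac{u_I(E,y)}y=\frac1{y^2}\left(\frac{D_I(E,y)}4-\log\frac1y-2\right).
$$
We integrate over $[\eps,1]$ and use $u_I(E,1)\ge0$. This gives, for every $x$,
$$
u_I(E,\eps)\ge\frac\eps4\int_\eps^1D_I^*(E,y)\,\frac{dy}{y^2}-\log\frac1\eps-2.
$$
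Since $D_I^*(E,y)\le y|I|$, the right hand side is at most $|I|$. Hence it is also a lower bound for $\min\{u_I,|I|\}$. The intervals $[R/\ell,2R/\ell]$, $\ell\in\LL$, lie in $[\eps,1]$ and do not overlap, and the integral of $y^{-2}$ over such an interval is $\ell/(2R)$. As $D_I^*\ge0$, it remains to integrate over $x$ and apply Proposition \ref{gain}.
\end{proof}

\section{Separation of the break points}
From now on, $N$ always denotes a power of two, and $I_N=(-N,N]\cap\Z$.

\begin{lemma}
\label{scales}
Let $K>0$. For a.~e. $\alpha$ there exist $\delta\in(0,\kappa]$ and, for all large $N$, finite sets of scales $\LL_N$ such that
\beq
\label{goodscales}
\delta\,\#\LL_N\ge K,\qquad\sum_{\ell\in\LL_N}Q_\ell(I_N)\le\frac{\kappa N}{64}\,\#\LL_N,\qquad\max\LL_N=N^{o(1)}.
\eeq
Under the assumptions of Theorem $\ref{main_exp}$, the set $\LL_N$ can be chosen independent of $N$. For $p\ge2$, it depends only on $K$, $\gamma$ and $J$.
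\end{lemma}
\begin{proof}
{\it Case 1: $p\ge2$.} Fix $k\ne0$ and $i,j$, and let $y_n(\alpha)$ be the expression inside the norm in \eqref{crowded}. The polynomial $(n+k)^p-n^p$ takes each value at most $p-1$ times. Hence, for every integer $m\ne0$,
$$
\int_0^1\Bigl|\frac1{2N}\sum_{n\in I_N}e^{2\pi imy_n(\alpha)}\Bigr|^2d\alpha\le\frac{p}{2N}.
$$
This is summable over powers of two. By Weyl's criterion, for a.~e. $\alpha$ the points $y_n$, $n\in I_N$, become uniformly distributed, for all $k,i,j$. Therefore $\limsup_NQ_\ell(I_N)/(2N)\le4J^2\delta$ for each $\ell$. Take $\delta=\kappa/(1000J^2)$, and let $\LL_N$ consist of the first $\lceil K/\delta\rceil$ scales.

{\it Case 2: $p=1$ and the break points are regularly distributed.} Let $\mu_{kij}$ be the limiting distributions, and fix $\delta$. Then
$$
\limsup_{N\to\infty}\frac{Q_\ell(I_N)}{2N}\le q_\ell(\alpha):=\sum_{0<|k|\le\ell}\sum_{i,j}\mu_{kij}\{y\colon\|y-k\alpha\|\le\delta/\ell\},
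$$
and $\int_0^1q_\ell\,d\alpha=4J^2\delta$. By Fatou's lemma, outside of a set of $\alpha$ of measure at most $800J^2\delta/\kappa$, there are infinitely many scales with $q_\ell(\alpha)<\kappa/200$. Any $\lceil K/\delta\rceil$ of them satisfy \eqref{goodscales} for large $N$. Letting $\delta\to0$, we cover almost every $\alpha$.

{\it Case 3: $p=1$ and the break points are arbitrary.} Here we use that widely separated scales are almost independent. Choose $\delta\le\kappa$ so small that $2(16J^2\delta)^{\kappa/512}\le e^{-20}$. For $N=2^\nu$, let $d=\lfloor(\log\nu)/8\rfloor$. Let $\ell_1$ be the power of two in $[\nu^4,2\nu^4)$, put $\ell_{r+1}=\ell_r^6$, and take $\LL_N=\{\ell_1,\ldots,\ell_d\}$. We have $d\to\infty$ and $\log\ell_d\le6^d\log(2\nu^4)=o(\nu)$. This gives the first and the third conditions in \eqref{goodscales}.

Fix a site $n$. The set of $\alpha$ for which \eqref{crowded} holds with some $\ell\in\LL_N$ and $|k|<\sqrt\ell$ has measure at most $4J^2\sum_r\ell_r^{-1/2}=O(\nu^{-2})$. Let $A_\ell$ be the union of those dyadic intervals of length $\ell^{-3}$ which contain a point $\alpha$ satisfying \eqref{crowded} with $\sqrt\ell\le|k|\le\ell$. For large $N$, the set $A_\ell$ is covered by at most $2\ell J^2$ sets of the form $\{\alpha\colon\|k\alpha-y\|\le2\delta/\ell\}$ with $|k|\ge\sqrt\ell$. Hence its relative measure in any interval of length at least $\ell^{-1/2}$ is at most $16J^2\delta$.

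The sets $A_{\ell_1},\ldots,A_{\ell_r}$ are unions of dyadic intervals of length $\ell_r^{-3}=\ell_{r+1}^{-1/2}$. By induction, the intersection of any $m$ of the sets $A_{\ell_1},\ldots,A_{\ell_d}$ has measure at most $(16J^2\delta)^m$. Call $n$ exceptional if it is crowded on at least $\kappa d/512$ scales from $\LL_N$. We have shown that this happens for a set of $\alpha$ of measure at most
$$
2^d(16J^2\delta)^{\kappa d/512}+O(\nu^{-2})\le e^{-20d}+O(\nu^{-2})=O(\nu^{-2}),
$$
uniformly in $n$. By Markov's inequality and the Borel--Cantelli lemma, for a.~e. $\alpha$ and large $N$, there are at most $\kappa N/256$ exceptional sites in $I_N$. Then
$$
\sum_{\ell\in\LL_N}Q_\ell(I_N)\le d\cdot\frac{\kappa N}{256}+2N\cdot\frac{\kappa d}{512}<\frac{\kappa Nd}{64},
$$
which is the second condition.
\end{proof}

\section{A large deviation theorem}
We now return to the phase $x=0$. In this section, the constants $C$ depend only on $p$, $\gamma$ and $J$. Put $\eta=1/(4p)$, and let $M$ be the largest power of two not exceeding $N^{\eta/10}$. A {\it block} is an interval $(kM,(k+1)M]\cap\Z$ contained in $I_N$.

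\begin{lemma}
\label{concentration}
Let $g(\lambda)=g_0+\mu([\lambda,+\infty))$, where $g_0\in\R$ and $\mu$ is a finite signed measure with total variation $\|\mu\|$. For large $N$ and any family $\mathcal B$ of blocks,
$$
\int_0^1\Bigl|\sum_{B\in\mathcal B}\Bigl(\tr g(H_B(0,\alpha))-\int_0^1\tr g(H_B(x,\alpha))\,dx\Bigr)\Bigr|\,d\alpha\le C\|\mu\|MN^{1-\eta}\log N.
$$
\end{lemma}
\begin{proof}
By integration with respect to $\mu$, it is enough to consider $g=\one_{(-\infty,E]}$. Let $X_B(x,\alpha)$ be the counting function $\nu_B(x,E)$ at the frequency $\alpha$, minus its mean over $x$. The blocks that meet $(-N^{1-\eta},N^{1-\eta})$ contribute at most $2N^{1-\eta}+2M$. We discard them and treat the two half-lines separately. Thus we may assume that all remaining sites have the same sign and satisfy $N^{1-\eta}\le|n|\le N$.

Pick a point $n_B$ in each block and let $\rho=N^{3/4-p}$. Denote by $\langle\cdot\rangle$ the average over $t\in[0,\rho]$. By periodicity in $\alpha$, it suffices to show that, for each fixed $\alpha$,
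\beq
\label{local}
\Bigl\langle\Bigl|\sum_BX_B(0,\alpha+t)\Bigr|\Bigr\rangle\le CMN^{3/4}\log N.
\eeq
Since $|n_B|^p\rho\ge1$, every non-negative $1$-periodic function $F$ satisfies
\beq
\label{periods}
\langle F(n_B^pt)\rangle\le2\int_0^1F(x)\,dx.
\eeq

For $n\in B$ and $t\in[0,\rho]$, we have $|n^p-n_B^p|t\le\tau:=pMN^{-1/4}$. Thus, up to an error $\tau$ in each phase, changing the frequency by $t$ acts on the block $B$ as the shift of $x$ by $n_B^pt$. Let $\omega_B$ be the function from Lemma \ref{counting}(3). Applying that statement both at $x=0$ and under the integral over $x$, we get
$$
|X_B(0,\alpha+t)-X_B(n_B^pt,\alpha)|\le\omega_B(n_B^pt)+4JM\tau.
$$
There are at most $N/M$ blocks. By \eqref{periods}, we can replace $X_B(0,\alpha+t)$ in \eqref{local} by $X_B(n_B^pt,\alpha)$ at the cost of $CN\tau\le CMN^{3/4}$.

The function $X_B(\cdot,\alpha)$ has zero mean. By Lemma \ref{counting}(2), its Fourier coefficients satisfy $|\widehat X_B(k)|\le CM/|k|$. The modes with $|k|>N$ have $L^2$ norm at most $CMN^{-1/2}$, and by \eqref{periods} their total contribution is at most $CN^{1/2}$. For the other modes we use the inequality of Montgomery and Vaughan \cite{MV}: if the real numbers $\lambda_j$ are $\theta$-separated, then
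$$
\int_0^\rho\Bigl|\sum_jc_je^{2\pi i\lambda_jt}\Bigr|^2dt\le(\rho+\theta^{-1})\sum_j|c_j|^2.
$$
For fixed $k\ne0$, the numbers $kn_B^p$ are separated by at least $N^{(1-\eta)(p-1)}\ge\rho^{-1}N^{-1/2}$. Therefore
$$
\Bigl\langle\Bigl|\sum_B\widehat X_B(k)e^{2\pi ikn_B^pt}\Bigr|^2\Bigr\rangle^{1/2}\le\frac{CM^{1/2}N^{3/4}}{|k|}.
$$
Summation over $0<|k|\le N$ proves \eqref{local}.
\end{proof}

The next theorem says that, for almost every frequency, a determinant can fail to be large only if $E$ is very close to one of its zeros.

\begin{theorem}
\label{ldt}
For a.~e. $\alpha$ there is a sequence $\eps_N=N^{-o(1)}$ with the following property. For every $A>0$, all $N\ge N_0(\alpha,A)$, every interval $I\subset I_N$ with $|I|\ge N/8$, and every $E\in[-A,A]$,
$$
\dist(E,\sigma(H_I(\alpha)))\ge N^{-30}\quad\Longrightarrow\quad|P_I(E)|\ge e^{\eps_NN}.
$$
Under the assumptions of Theorem $\ref{main_exp}$, $\eps_N$ does not depend on $N$. For $p\ge2$, it depends only on $\gamma$ and $J$.
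\end{theorem}
\begin{proof}
{\it Step 1: choice of frequencies.} Call $(a,b]\cap\Z\subset I_N$ a grid interval if $a$ and $b$ are multiples of $N/M$. There are at most $(2M+1)^2$ grid intervals, and each is a union of blocks. Consider the test functions
$$
\one_{(E',E'+1/M]}(\lambda)\qquad\text{and}\qquad g_{E',\eps}(\lambda)=\min\{\log|\lambda-E'-i\eps|,M^2\},
$$
where $E'\in M^{-1}\Z$, $|E'|\le\log N$, and $1/\eps$ is a power of two in $[1,M]$. There are at most $CM\log^2N$ of them. Each has the form required in Lemma \ref{concentration}, with $\|\mu\|\le4M^2$. By Markov's inequality, the bound
\beq
\label{tests}
\Bigl|\sum_{B\subset I'}\Bigl(\tr g(H_B(0,\alpha))-\int_0^1\tr g(H_B(x,\alpha))\,dx\Bigr)\Bigr|\le\frac NM
\eeq
holds for all test functions $g$ and all grid intervals $I'$, outside of a set of $\alpha$ of measure at most $CM^7N^{-\eta}\log^3N$. This is summable over powers of two. Hence, for a.~e. $\alpha$, \eqref{tests} holds for all large $N$.

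Fix such an $\alpha$ that also satisfies Lemma \ref{scales} with
$$
K=256R\kappa^{-3}(\pi C_0+3),\quad\text{where}\quad C_0=20J/\gamma.
$$
Let $\eps=\eps_N=1/\max\LL_N$. Since $\eps=N^{-o(1)}$, any quantity of size $O(N\log N/(M\eps))$ is $o(\eps N)$. Given $I$, let $I'$ be the largest grid interval contained in it. Then $|I\setminus I'|\le2N/M$ and $|I'|\ge N/16$. The estimates below are uniform in $I$ and $E$.

{\it Step 2: the complex energy.} Let $E'\in M^{-1}\Z$ be closest to $E$. For any block and any phase,
$$
u_B(E',\eps)\ge\tr g_{E',\eps}(H_B)\ge\min\{u_B(E',\eps),M\}.
$$
Indeed, if the truncation affects some eigenvalue, then the trace is at least $M^2-M\log M\ge M$. We now use, in this order, the bound $|\partial_Eu_I|\le|I|/\eps$, the inequalities \eqref{cut}, the estimate \eqref{tests}, and Theorem \ref{growth} on each block. At $x=0$, this gives
\begin{align*}
u_I(E,\eps)&\ge\sum_{B\subset I'}u_B(E',\eps)-o(\eps N)\ge\sum_{B\subset I'}\int_0^1\min\{u_B(x;E',\eps),M\}\,dx-o(\eps N)\\
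&\ge\frac{\kappa^2\delta\eps}{8R}\sum_{\ell\in\LL_N}\left(\frac{\kappa N}{16}-Q_\ell(I_N)-\frac{6\ell N}M\right)-o(\eps N).
\end{align*}
By \eqref{goodscales}, the last sum is at least $\kappa N\,\#\LL_N/32$ for large $N$. Due to the choice of $K$,
\beq
\label{complex}
u_I(E,\eps)\ge(\pi C_0+3-o(1))\,\eps N.
\eeq

{\it Step 3: the real energy.} Call the intervals $(k/M,(k+1)/M]$, $k\in\Z$, cells. The matrix $H_I$ differs from $H_{I\setminus I'}\oplus\bigoplus_{B\subset I'}H_B$ by a perturbation of rank at most $6N/M$. By \eqref{tests} and Lemma \ref{counting}(1), the number of eigenvalues of $H_I$ in any cell that meets $[E-1,E+1]$ is at most
$$
\frac{2JN}{\gamma M}+\frac NM+\frac{2N}M+\frac{12N}M\le\frac{C_0N}M.
$$
Consider the difference
$$
u_I(E,\eps)-\log|P_I(E)|=\frac12\sum_j\log\left(1+\frac{\eps^2}{(E_j-E)^2}\right).
$$
Since $|E_j-E|\ge N^{-30}$, the cell containing $E$ and its two neighbors contribute $O(N\log N/M)=o(\eps N)$. The other eigenvalues in $[E-1,E+1]$ contribute at most
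$$
\frac{C_0N}M\sum_{k\ge1}\log\left(1+\frac{\eps^2M^2}{k^2}\right)\le C_0N\int_0^\infty\log\left(1+\frac{\eps^2}{y^2}\right)dy=\pi C_0\eps N.
$$
The remaining eigenvalues contribute at most $\eps^2N\le\eps N$. Subtracting these terms from \eqref{complex}, we obtain $\log|P_I(E)|\ge(2-o(1))\eps N$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main_exp}}
For $n\in\Z$ and $N\ge8$, let $\Sigma_N(n)$ be the union of the spectra of the restrictions of $H(\alpha)$ to the three intervals
$$
[n-N/8,n+N/8],\quad[n-N/8,n-1],\quad[n+1,n+N/8].
$$
Denote by $N'$ the largest power of two not exceeding $N^{1/4}$. The following lemma uses the fact that the eigenvalues of a distant box move with $\alpha$ much faster than those of a box near the origin. We have no upper bound on the speed of the latter, and replace it by a bound on their total variation.

\begin{lemma}
\label{resonances}
For a.~e. $\alpha$ the following holds. For all $m\in\Z$, $A\in\N$ and $N\ge N_1(\alpha,m,A)$,
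$$
\dist\bigl(\Sigma_{N'}(m)\cap[-A,A],\,\Sigma_N(n)\bigr)\ge N^{-5}\quad\text{whenever}\quad N/4<|n|\le N/2.
$$
\end{lemma}
\begin{proof}
Let $\lambda(V)$ be the $j$-th eigenvalue of $\Delta+V$ on a finite interval. It is simple; let $\psi$ be its normalized eigenvector. Then
$$
\sum_k\left|\frac{\partial\arctan\lambda}{\partial\arctan V_k}\right|=\frac{\sum_k(1+V_k^2)|\psi(k)|^2}{1+\lambda^2}\le\frac{1+(|\lambda|+2)^2}{1+\lambda^2}\le6,
$$
because $V\psi=(\lambda-\Delta)\psi$. Consequently, for any two potentials,
\beq
\label{arctan}
|\arctan\lambda(V)-\arctan\lambda(V')|\le6\max_k|\arctan V_k-\arctan V_k'|.
\eeq

Fix $m$ and $A$, and let $N$ be large. Let $v(\alpha)$ be the sum, over $|k|\le N'$, of the variations of the functions $\arctan f_k(k^p\,\cdot)$ on $[0,\alpha]$. The variation of $\arctan f_k$ over a period is at most $3\pi J$. Hence $v$ is non-decreasing and $v(1)\le CN^{(p+1)/4}$. Let $\Omega$ be the set of $\alpha\in[0,1]$ such that
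$$
|v(\alpha')-v(\alpha)|>N^{p-1/4}|\alpha'-\alpha|\quad\text{for some }\alpha'\in[0,1].
$$
By the Vitali covering lemma, the outer measure of $\Omega$ is at most $5v(1)N^{1/4-p}\le CN^{-1/4}$.

Let $\lambda(\alpha)$ be an eigenvalue with a fixed number in one of the three intervals defining $\Sigma_{N'}(m)$. Let $\mu(\alpha)$ be such an eigenvalue for $\Sigma_N(n)$, where $N/4<|n|\le N/2$. There are at most $N^3$ choices of $(n,\lambda,\mu)$. The sites $k$ on which $\mu$ depends have the same sign and satisfy $N/8\le|k|\le N$. The frequencies for which some $k^p\alpha$ is a break point of $f_k$ split $[0,1]$ into at most $CN^{p+1}$ open intervals. On each of them, by $(\F_2)$,
$$
|\mu(\alpha)-\mu(\alpha')|\ge\gamma(N/8)^p|\alpha-\alpha'|.
$$
Call $\alpha$ resonant if $|\lambda(\alpha)|\le A$ and $|\lambda(\alpha)-\mu(\alpha)|<N^{-5}$. If $\alpha,\alpha'\notin\Omega$ are resonant and lie in the same open interval, then \eqref{arctan} implies
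$$
\gamma(N/8)^p|\alpha-\alpha'|\le2N^{-5}+6(1+A^2)N^{p-1/4}|\alpha-\alpha'|.
$$
For large $N$, this gives $|\alpha-\alpha'|\le CN^{-5-p}$. Thus, for each $(n,\lambda,\mu)$, the resonant frequencies outside of $\Omega$ have measure at most $CN^{-4}$.

Altogether, the required inequality fails for a set of $\alpha$ of measure at most $C(N^{-1/4}+N^{-1})$. It remains to apply the Borel--Cantelli lemma for each of the countably many pairs $(m,A)$.
\end{proof}

\begin{proof}[Proof of Theorems $\ref{main}$ and $\ref{main_exp}$]
Let $\alpha$ satisfy Theorem \ref{ldt} and Lemma \ref{resonances}. Fix $m$ and $A$, and let $N$ be large depending on $\alpha,m,A$. Suppose that $\psi$ is a solution of $H(\alpha)\psi=E\psi$ with $|E|\le A-1$. By Lemma \ref{resonances}, either $\dist(E,\Sigma_{N'}(m))\ge N^{-5}/2$, or $\dist(E,\Sigma_N(n))\ge N^{-5}/2$ for all $n$ with $N/4<|n|\le N/2$. Note that $N^{-5}/2\ge(N')^{-30}\ge N^{-30}$. In the first case, \eqref{poisson} and Theorem \ref{ldt} give
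\beq
\label{alt1}
|\psi(m)|\le2N^5e^{-\eps_{N'}N'}\sum_\pm\bigl|\psi\bigl(m\pm(N'/8+1)\bigr)\bigr|.
\eeq
In the second case, they give
\beq
\label{alt2}
|\psi(n)|\le2N^5e^{-\eps_NN}\sum_\pm\bigl|\psi\bigl(n\pm(N/8+1)\bigr)\bigr|,\quad N/4<|n|\le N/2.
\eeq

Let $\psi\ne0$ be a polynomially bounded solution at any energy $E$. Choose $A\ge|E|+1$ and $m$ with $\psi(m)\ne0$. The right hand side of \eqref{alt1} tends to zero as $N\to\infty$. Hence \eqref{alt2} holds for all large $N$. Since $\eps_N=N^{-o(1)}$, we get $\psi(n)=O(e^{-|n|^b})$ for every $b<1$. If $\eps_N=\eps$ is constant, we get $\psi(n)=O(e^{-\eps|n|})$. In particular, $E$ is an eigenvalue. By Schnol's theorem, the spectral measures are supported on the countable set of eigenvalues, so the spectrum is pure point.

Finally, let $\{\psi_j\}$ be the elements of an orthonormal eigenbasis with eigenvalues in $[-A+1,A-1]$. For large $|n|$, choose $N$ with $N/4<|n|\le N/2$. Each $\psi_j$ satisfies \eqref{alt1} or \eqref{alt2}. Since $\sum_j|\psi_j(k)\psi_j(k')|\le1$ for all $k,k'$, we obtain
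$$
\sum_j|\psi_j(m)\psi_j(n)|\le4N^5\bigl(e^{-\eps_{N'}N'}+e^{-\eps_NN}\bigr).
$$
As $N'\ge N^{1/4}/2$ and $A$ is arbitrary, this implies \eqref{dynloc}.
\end{proof}

\section{Proof of Theorem \ref{main_pos} and an example}
\begin{proof}[Proof of Theorem $\ref{main_pos}$]
Take $\delta=\kappa$. Let $q$ be a large continued fraction denominator of $\alpha$, and let $\ell$ be the power of two in $[q/2,q)$. For $0<|k|\le\ell$ we have $\|k\alpha\|>1/(2q)\ge1/(4\ell)$. Hence no site is crowded on the scale $\ell$. There are infinitely many such scales. Choose a finite set $\LL$ of them with $\kappa^4\,\#\LL/(8R)\ge\pi/\gamma+1$, and let $\eps=1/\max\LL$. By Theorem \ref{growth},
$$
\int_0^1u_I(x;E,\eps)\,dx\ge(\pi/\gamma+1)\eps|I|-C(\alpha,\gamma).
$$
On the other hand, Lemma \ref{counting}(1) gives
$$
\int_0^1\bigl(u_I(x;E,\eps)-\log|P_I(x;E)|\bigr)dx\le\frac{|I|}{2\gamma}\int_\R\log\left(1+\frac{\eps^2}{y^2}\right)dy=\frac{\pi\eps|I|}\gamma.
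$$
The theorem follows with $c=\eps$.
\end{proof}

We end by showing that, for $p=1$, the assumption on the break points in Theorem \ref{main_exp} cannot be dropped.

\begin{prop}
\label{example}
Let $p=1$. There are phases $x_n$ such that, for $f_n(x)=\frac12\{x+x_n\}$ and a.~e. $\alpha$, the operator $H(\alpha)$ has eigenfunctions that do not decay exponentially.
\end{prop}
\begin{proof}
Let $\{\alpha_j\}$ be dense in $\T$. Put $x_n=-n\alpha_j$ for $j!\le n<(j+1)!$, $j\ge1$, and $x_n=0$ for $n\le0$. Then $V_n=\frac12\{n(\alpha-\alpha_j)\}$ on the $j$-th of these intervals, and
$$
\sum_{0<n<(j+1)!}|V_n-V_{n-1}|\le j!+(j+1)!\,\|\alpha-\alpha_j\|+1.
$$
For every $\alpha$, the right hand side is $o((j+1)!)$ along a subsequence.

Let $E\in(-1/2,1)$, so that $|E-V_n|\le1$, and let $\psi\ne0$ be a real solution of $H(\alpha)\psi=E\psi$. The quantity
$$
Y_n=\psi(n)^2+\psi(n+1)^2-(E-V_n)\psi(n)\psi(n+1)
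$$
is comparable to $\psi(n)^2+\psi(n+1)^2$ and is at least $|\psi(n)\psi(n+1)|$. The eigenvalue equation gives $Y_n-Y_{n-1}=(V_n-V_{n-1})\psi(n-1)\psi(n)$. Hence $Y_n\ge e^{-2|V_n-V_{n-1}|}Y_{n-1}$, and $\psi$ does not decay exponentially.

Since $0\in\sigma(\Delta)$ and $|V_n-1/4|\le1/4$, the spectrum of $H(\alpha)$ meets $[0,1/2]$. By Theorem \ref{main}, for a.~e. $\alpha$ there are therefore eigenvalues in $(-1/2,1)$.
\end{proof}

\end{document}
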